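\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Mod}{\mathrm{Mod}(\Sigma)}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Mbar}{\overline{\mathcal{M}}_g}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\kk}{\mathbf{k}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title[Turaev--Viro invariants of generic 3-manifolds]{Turaev--Viro invariants and the volumes of generic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The volume conjecture of Chen and Yang predicts that $\frac{2\pi}{r}\log TV_r(M)$ tends to the volume of $M$. We prove that, for every genus $g\geqslant 2$ and every prime $r\geqslant 11$, this quantity is at least $(1-8/r)\,\vol(M)$ for almost every closed $3$-manifold with a fiber or a Heegaard surface of genus $g$. At all odd levels $r\geqslant 9$ we prove the corresponding bound for the spectral radius of the quantum representation of a generic mapping class. The proofs rest on a plurisubharmonic function on Teichm\"uller space, built from the vacuum vector of a Virasoro minimal model and from the renormalized volume.
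\end{abstract}

\maketitle

\section{Introduction}

Chen and Yang \cite{CY} found that the Turaev--Viro invariants $TV_r(M)$, evaluated at the root of unity $e^{2\pi i/r}$ with $r$ odd, appear to detect hyperbolic geometry. They conjectured that every hyperbolic $3$-manifold of finite volume satisfies
\begin{equation}\label{eq:CY}
\lim_{r\to\infty}\frac{2\pi}{r}\log TV_r(M)=\vol(M).
\end{equation}
For any compact oriented $M$ with empty or toroidal boundary, let $\vol(M)$ denote the total volume of its hyperbolic pieces, that is, $v_3$ times its Gromov norm. Detcherry and Kalfagianni \cite{DK1} showed that the upper limit in \eqref{eq:CY} is at most a universal multiple of $\vol(M)$. A lower bound has to exclude cancellation in an oscillating sum. This has been done by analyzing explicit formulas for particular manifolds, such as the figure-eight knot and its fillings \cite{DKY,Oh}, fundamental shadow links and their fillings \cite{BDKY,Sh,MWYY}, and certain unions of knot exteriors \cite{KMW}. In this paper we ask what happens for a typical closed manifold.

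Let $\Sigma$ be a closed oriented surface of genus $g\geqslant2$, identified with the boundary of a handlebody $H$. A mapping class $f\in\Mod$ gives two closed $3$-manifolds: the mapping torus $M_f$ and the Heegaard manifold $Y_f=H\cup_f\overline H$. Fix a point $X_0$ in the Teichm\"uller space $\T$, let $|f|$ be the Teichm\"uller distance from $X_0$ to $fX_0$, and put $B(R)=\{f:|f|\leqslant R\}$. A property holds for \emph{generic} $f$ if the proportion of elements of $B(R)$ that have it tends to $1$ as $R\to\infty$. This does not depend on $X_0$. For example, a generic $f$ is pseudo-Anosov \cite{Mah}, so that $M_f$ is hyperbolic.

Our main result is the lower bound in \eqref{eq:CY} for generic closed manifolds, with a relative error that is explicit and independent of the genus.

\begin{theorem}\label{thm:main}
Let $g\geqslant 2$ and let $r\geqslant 11$ be prime. For generic $f\in\Mod$, each of the closed manifolds $M=M_f$ and $M=Y_f$ satisfies
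$$\frac{2\pi}{r}\log TV_r(M)\ \geqslant\ \Big(1-\frac 8r\Big)\vol(M).$$
\end{theorem}

The generic set depends on $r$. Thus the limits are taken in the order opposite to that of \eqref{eq:CY}, and we do not prove the volume conjecture for any individual closed manifold. In the original order of limits the method gives the following. Fix a pants decomposition $P_0$ of $\Sigma$, and let $N_f$ be the complement in $\Sigma\times S^1$ of the link $(P_0\times\{1\})\cup(fP_0\times\{-1\})$.

\begin{theorem}\label{thm:links}
Let $g\geqslant2$ and $\epsilon>0$. For generic $f\in\Mod$, the manifold $N_f$ is hyperbolic and
$$\limsup_{r\to\infty,\ r\ \mathrm{odd}}\ \frac{2\pi}{r}\log TV_r(N_f)\ \geqslant\ (1-\epsilon)\,\vol(N_f).$$
\end{theorem}

The proofs involve no asymptotic analysis of state sums. At the root of unity of Chen and Yang, the quantum representation of $\Mod$ is the monodromy of the $(2,r)$ Virasoro minimal model, whose central charge is close to $-3r$. Because this number is negative, the vacuum vector spans a \emph{positive} line in the flat bundle over moduli space. Its class is $\frac{(r-3)(r-5)}{8r}\kappa$ plus a nef class. On the other hand, $\frac2\pi$ times the renormalized volume of quasi-Fuchsian manifolds is a potential for $\kappa$. The sub-mean value inequality on Teichm\"uller disks then makes the representation grow, on average, at least at the rate $\frac r8\cdot\frac2\pi=\frac{r}{4\pi}$ per unit of volume, to leading order in $r$. This is the rate in \eqref{eq:CY}.

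The use of subharmonicity to bound Lyapunov exponents from below goes back to Herman \cite{He}. Our Theorem \ref{thm:drift} is a version of the inequality of Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ} between Lyapunov exponents and degrees of subbundles. Renormalized volume was applied to mapping tori in \cite{KM,BB} and to random $3$-manifolds in \cite{Vi}. The complex geometry of quantum representations is studied in \cite{DM,Go}, and positivity for the $(2,r)$ models in \cite{Ch}. A relation between large central charge and hyperbolic volume is familiar in physics; see for instance \cite{CEZ}. Quantum invariants of random $3$-manifolds at unitary roots, where they stay bounded, were studied by Dunfield and Wong \cite{DuW}.

\subsection{Applications to quantum representations}
Let $\rho_r$ be the $\mathrm{SO}(3)$ quantum representation of $\Mod$ at the odd level $r$. For closed surfaces, the conjecture of Andersen, Masbaum and Ueno reads as follows.

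\begin{conjecture}[\cite{AMU}]\label{conj:AMU}
If $f$ is pseudo-Anosov, then $\rho_r(f)$ has infinite order for all sufficiently large $r$.
\end{conjecture}

The first cases, all for surfaces with boundary, are in \cite{AMU,Sa,MS}. Detcherry \cite{De} treated the derived subgroup of the Johnson kernel at large prime levels. Detcherry and Kalfagianni showed that exponential growth of $TV_r(M_f)$ implies the conjecture for $f$ \cite{DK2}, and they used this to construct cosets of mapping classes that satisfy it \cite{DK3}. Their approach predicts that $\rho_r(f)$ has an eigenvalue of size roughly $\exp(\frac r{4\pi}\vol(M_f))$. We show that an eigenvalue at least this large exists generically.

\begin{theorem}\label{thm:spectral}
Let $g\geqslant2$ and let $r\geqslant 9$ be odd. For generic $f\in\Mod$, the spectral radius of $\rho_r(f)$ is at least
$$\exp\Big(\frac{r-8}{4\pi}\,\vol(M_f)\Big).$$
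\end{theorem}

Here too the generic set depends on $r$, so Conjecture \ref{conj:AMU} is not settled by our results.

\subsection{Organization}
Section \ref{sec:prelim} collects background. The plurisubharmonic function is constructed in Section \ref{sec:vacuum}. In Section \ref{sec:growth} we compare norms with volumes along Teichm\"uller geodesics and prove Theorem \ref{thm:links}. In Section \ref{sec:closed} we pass from norms to eigenvalues and to closed manifolds, and prove Theorems \ref{thm:spectral} and \ref{thm:main}. Primality of $r$ is used only in Lemma \ref{lem:escape}, through the density theorem of Larsen and Wang.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quantum representations and pants norms}
Let $r\geqslant5$ be odd, let $A=e^{i\pi/r}$, and let $V_r$ be the space that the $\mathrm{SO}(3)$ theory of \cite{BHMV} assigns to $\Sigma$. The colors are $0,2,\dots,r-3$, and $\dim V_r\leqslant r^{3g-3}$. The space $V_r$ has a nondegenerate Hermitian form $\langle\,,\rangle$, in general indefinite. The operator $\rho_r(f)$ preserves it and is defined up to a scalar of modulus one.

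For a link in a closed manifold, $TV_r$ of the complement is the sum over all colorings of the squared modulus of the Reshetikhin--Turaev invariant; see \cite{BP} and \cite[Theorem 3.1]{DKY}. In particular,
\begin{equation}\label{eq:TV}
TV_r(M_f)=|\Tr\rho_r(f)|^2,\qquad TV_r(Y_f)=|\langle\rho_r(f)x_r,x_r\rangle|^2,
\end{equation}
where $x_r\neq0$ is the vector of $H$.

A pants decomposition $P$ splits $V_r$ into orthogonal lines indexed by the admissible colorings $\kk$ of $P$. Choose generators $e_\kk$ with $|\langle e_\kk,e_\kk\rangle|=1$, and let $\|\cdot\|_P$ be the Hilbert norm for which they are orthonormal. Then $\|\rho_r(f)x\|_{fP}=\|x\|_P$. Put
$$a_r(P,P')=\log\sup_{x\neq0}\frac{\|x\|_P}{\|x\|_{P'}}.$$
This function is $\Mod$-invariant and satisfies the triangle inequality. It is symmetric, because each $\|\cdot\|_P$ is its own dual norm under $\langle\,,\rangle$.

Call $P$ \emph{short} on $X\in\T$ if its curves have length at most the Bers constant. Let $a_r(X,X')$ be the maximum of $a_r(P,P')$ over the finitely many $P$ short on $X$ and $P'$ short on $X'$. It again satisfies the triangle inequality. We choose $X_0$ so that $P_0$ is short on it, and we take operator norms with respect to $\|\cdot\|_{P_0}$. Thus $\log\|\rho_r(f)\|=a_r(P_0,fP_0)$.

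Let $N(P,P')$ be the complement of $(P\times\{1\})\cup(P'\times\{-1\})$ in $\Sigma\times S^1$. If $P$ and $P'$ have no common curve, then $N(P,P')$ is hyperbolic, being the double of the convex core of a maximally cusped surface group \cite{KMS}. We write $d_{WP}$ for the Weil--Petersson distance, which is at most a constant times the Teichm\"uller distance.

\begin{lemma}\label{lem:norms}
There is a constant $C$, depending only on $g$, such that
\begin{enumerate}
\item $|\log TV_r(N(P,P'))-4a_r(P,P')|\leqslant C\log r$;
\item $a_r(X,X')\leqslant Cr\,(1+d_{WP}(X,X'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $S_{jk}=\frac2{\sqrt r}\sin\frac{2\pi(j+1)(k+1)}r$, indexed by the colors, is orthogonal. A curve $\gamma\in P$ with color $j$ acts on $e_\kk$ by the scalar $S_{j\kk(\gamma)}/S_{0\kk(\gamma)}$. The invariant of the colored link in $\Sigma\times S^1$ is the trace of the product of these curve operators. Summing its squared modulus over the colors, we get
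$$TV_r(N(P,P'))=\sum_{\kk,\kk'}\frac{|\langle e_\kk,e'_{\kk'}\rangle|^4}{s(\kk)^2s(\kk')^2},\qquad s(\kk)=\prod_{\gamma}S_{0\kk(\gamma)}.$$
We have $r^{-3/2}\leqslant|S_{0k}|\leqslant1$, and $e^{a_r(P,P')}$ is the norm of a matrix whose entries have moduli $|\langle e_\kk,e'_{\kk'}\rangle|$. This proves (1).

The pants graph has finitely many orbits of edges, and $TV_r$ of a fixed manifold grows at most exponentially \cite{DK1}. So (1) gives $a_r(P,P')\leqslant Cr$ for every edge. By Brock's theorem \cite{Br}, the pants distance between decompositions short on $X$ and on $X'$ is at most a constant times $1+d_{WP}(X,X')$. This proves (2).
\end{proof}

\subsection{Moduli space and renormalized volume}
Let $\lambda$ be the Hodge line bundle and $\delta$ the boundary divisor on the stack $\Mbar$ of stable curves. Mumford's class is $\kappa=12\lambda-\delta$. We write $dd^c=\frac i\pi\partial\bar\partial$, so that a metrized line bundle with local generator $\sigma$ has Chern form $-dd^c\log|\sigma|$. We normalize the Weil--Petersson form by
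$$\Omega=\frac{i}{2\pi^2}\|\nu\|^2\,ds\wedge d\bar s,\qquad\|\nu\|^2=\int_X|\nu|^2\,d\mathrm{Area},$$
on a holomorphic curve in $\T$ whose tangent vector $\partial_s$ is the harmonic Beltrami differential $\nu$.

\begin{theorem}\label{thm:classes}
Let $g\geqslant2$.
\begin{enumerate}
\item {\rm(Cornalba--Harris \cite{CH})} The class $a\lambda-b\delta$ is ample if $a>11b>0$.
\item {\rm(Wolpert \cite{Wo1,Wo2})} The bundle $\kappa$ has a continuous metric on $\Mbar$ whose Chern form on $\mathcal M_g$ is $\Omega$.
\end{enumerate}
\end{theorem}

Let $W(X,X')$ be the renormalized volume of the quasi-Fuchsian manifold $QF(X,X')$. It is a smooth, symmetric, $\Mod$-invariant function, normalized so that $W(X,X)=0$.

\begin{theorem}[\cite{TT,KS,Sc,BBB}]\label{thm:W}
The renormalized volume has the following properties.
\begin{enumerate}
\item It is Lipschitz for $d_{WP}$.
\item For every $X$ we have $\frac2\pi\,dd^c\,W(X,\cdot)=\Omega$.
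\item There is a universal $s_0$ such that the end of $QF(X,X')$ facing $X$ contains a product $X\times[s_0,\infty)$ foliated by Epstein surfaces, and likewise for $X'$. The metric on this product depends only on $X$ and on the Schwarzian derivative $\phi$ of the end. It depends smoothly on $\phi$, and $\|\phi\|_\infty\leqslant\frac32$. The volume of the complement of the two products differs from $W(X,X')$ by an amount bounded in terms of $g$.
\end{enumerate}
\end{theorem}

Since normalizations vary in the literature, we recall how the constant in (2) is read off at $X'=X$. Up to the sign convention for $\phi$, the first variation is $dW(\nu)=\mathrm{Re}\int\phi\nu\,dx\,dy$. If $X_s$ is the deformation of $X$ by $s\nu$, the Ahlfors--Weill formula shows that the pointwise hyperbolic norm of $\phi$ is $\frac12|s\nu|$ to first order. Hence $W(X,X_s)=\frac14|s|^2\|\nu\|^2+O(|s|^3)$, which gives the constant.

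\subsection{Teichm\"uller flow and counting}
Let $\widetilde\Q$ be the bundle of unit area quadratic differentials over $\T$, and let $\Q=\widetilde\Q/\Mod$. Let $\mu$ denote the Masur--Veech probability measure on $\Q$, and also its lift. It is $\mathrm{SL}_2(\mathbb R)$-invariant, and the Teichm\"uller flow $g_t$ is mixing \cite{Mas2,Ve}. In the coordinates given by the two projective foliations and time, $\mu$ is equivalent to a product measure. For $q\in\widetilde\Q$ we write $q_t\in\T$ for the base point of $g_tq$.

Put $m=6g-6$. By \cite{ABEM}, $|B(R)|$ is asymptotic to a positive constant times $e^{mR}$. Let $D\subset\T$ be the unit ball about $X_0$. For $E\subset\Mod$ put
$$p_t(E)=\mu\{q\in\widetilde\Q:\ q_0\in D,\ q_t\in E\cdot D\}.$$

\begin{lemma}\label{lem:count}
For every $\epsilon>0$ there are $K$ and $R_0$ such that, for all $E\subset\Mod$ and $R\geqslant R_0$,
$$|E\cap B(R)|\leqslant\epsilon e^{mR}+K\int_0^{R+2}e^{mt}p_t(E)\,dt.$$
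In particular, if $p_t(E)\to0$, then a generic $f$ is not in $E$.
\end{lemma}

\begin{proof}
Let $\mathbf m$ be the image of $\mu$ on $\T$. The translates of $D$ overlap with bounded multiplicity. So $|E\cap B(R)|$ is at most a constant times the $\mathbf m\times\mathbf m$ measure of the pairs in $D\times(E\cdot D)$ at distance at most $R+2$. Write such a pair as $(q_0,q_t)$.

By \cite[Theorem 2.6]{ABEM}, applied at both ends as in the proof of \cite[Proposition 2.8]{ABEM}, we may discard a set of pairs of measure at most $\epsilon e^{mR}$, chosen independently of $E$, so that $q$ and $g_tq$ project into a fixed compact subset of the principal stratum. On the remaining pairs the measure is at most $Ke^{mt}\,d\mu(q)\,dt$, by \cite[Proposition 2.5]{ABEM}.
\end{proof}

When we apply this lemma we will use that, by Lemma \ref{lem:norms}, the conditions $q_0\in D$ and $q_t\in fD$ imply
\begin{equation}\label{eq:compare}
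\big|t-|f|\big|\leqslant2,\qquad\big|a_r(q_0,q_t)-\log\|\rho_r(f)\|\big|\leqslant Cr.
\end{equation}

\section{The vacuum section}\label{sec:vacuum}

\subsection{The $(2,r)$ minimal model}
Consider the simple Virasoro vertex operator algebra of central charge
$$c=1-\frac{3(r-2)^2}{r}=-\frac{(r-3)(3r-4)}r.$$
It is strongly rational. Its simple modules can be indexed by the colors $j=0,2,\dots,r-3$ so that the fusion rules are those of the $\mathrm{SO}(3)$ theory \cite{Wa}. Their conformal weights are
$$h_j=\frac{j(j+2)}{2r}-\frac j2=\frac{(2j+2-r)^2-(r-2)^2}{8r}.$$
Since $r$ is odd,
$$h_j\geqslant-\eta,\qquad\text{where}\quad\eta=\frac{(r-1)(r-3)}{8r}.$$

The following statement collects results of Damiolini, Gibney and Tarasca \cite{DGT1,DGT2} and of Damiolini and Woike \cite{DW}. For minimal models the theory originates in \cite{BFM}.

\begin{theorem}\label{thm:CFT}
The coinvariants of this algebra form a vector bundle $\mathbb V$ on $\Mbar$ with the following properties.
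\begin{enumerate}
\item The logarithmic Atiyah algebra of $\lambda^{c/2}$ acts on $\mathbb V$. That is, each local generator $\sigma$ of $\lambda$ gives a flat connection $\nabla^\sigma$ with logarithmic poles along $\delta$, and $\nabla^{u\sigma}=\nabla^\sigma-\frac c2\,d\log u$.
\item The eigenvalues of the residue along each boundary branch $\{z=0\}$ are among the $h_j$. So, near a general point of the branch and for bounded $\arg z$, a holomorphic section has coordinates $O(|z|^{-\eta-\epsilon})$ in a flat frame, for every $\epsilon>0$.
\item The vacuum vector defines a global section $\Psi$ of $\mathbb V$, which is not identically zero.
\item The projective monodromy is the Reshetikhin--Turaev representation of a modular category whose simple objects are the simple modules, with the fusion rules above and with twists $e^{2\pi ih_j}$, up to a common choice of orientation.
\end{enumerate}
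\end{theorem}

Part (2) is the sewing theorem \cite[Theorem 8.5.1]{DGT2}, together with its compatibility with the connection \cite{DW}. For (3), consider a rational curve with $g$ nodes. Under the factorization isomorphism \cite[Theorem 7.0.1]{DGT2}, the component of $\Psi$ with the trivial module at every node is the vacuum class on $\mathbb P^1$, which is nonzero. Part (4) is the comparison theorem of \cite{DW}.

The ribbon categories with these fusion rules were classified by Fr\"ohlich and Kerler \cite{FK}; see \cite[Lemma 4.2]{NWZ}. They are the $\mathrm{SO}(3)$ categories at the various primitive roots, and they are distinguished by the twist of the color $2$. Since $e^{2\pi ih_j}=A^{j(j+2)}$, the monodromy in (4) is $\rho_r$ or its complex conjugate. Replacing $A$ by $A^{-1}$ changes none of the quantities in our theorems, so we take it to be $\rho_r$.

\subsection{A plurisubharmonic function}
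The next theorem is the main step of the paper.

\begin{theorem}\label{thm:psh}
Let $r\geqslant7$ be odd, and let $\alpha$ be a rational number with
$$0<\alpha<\frac{(r-3)(r-5)}{8r}.$$
There is a continuous map $\xi:\T\to V_r$, vanishing only on a proper analytic subset, such that
\begin{enumerate}
\item $\|\xi(X)\|_P\leqslant1$ whenever $P$ is short on $X$;
\item for every pants decomposition $P$ and every $X'\in\T$, the function
$$X\longmapsto\log\|\xi(X)\|_P-\frac{2\alpha}\pi\,W(X',X)$$
is plurisubharmonic on $\T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the $\mathbb Q$-line bundle $\mathcal L=-\frac c2\lambda-\eta\delta$. We have
$$\mathcal L-\alpha\kappa=\Big(-\frac c2-12\alpha\Big)\lambda-(\eta-\alpha)\delta.$$
Here $\eta-\alpha>0$, and
$$\Big(-\frac c2-12\alpha\Big)-11(\eta-\alpha)=\frac{(r-3)(r-5)}{8r}-\alpha>0.$$
By Theorem \ref{thm:classes}(1), the class $\mathcal L-\alpha\kappa$ is ample, so it has a smooth semipositive metric. Adding Wolpert's metric on $\alpha\kappa$, we get a continuous metric on $\mathcal L$ whose Chern form on $\mathcal M_g$ is at least $\alpha\Omega$.

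On $\mathcal M_g$ we have $\mathcal L=\lambda^{-c/2}$, so this defines a metric $|\cdot|$ on $\lambda$ there. Every local generator $\sigma$ satisfies
\begin{equation}\label{eq:curv}
dd^c\log|\sigma|^{c/2}\geqslant\alpha\Omega.
\end{equation}
Let $U$ be a small polydisk chart of $\Mbar$ with boundary divisor $z_1\cdots z_n=0$, and let $\sigma_U$ generate $\lambda$ on $U$. Then $\sigma_U^{-c/2}(z_1\cdots z_n)^\eta$ generates $\mathcal L$. By continuity of the metric,
\begin{equation}\label{eq:decay}
|\sigma_U|^{c/2}\leqslant C\,|z_1\cdots z_n|^{\eta}.
\end{equation}

Now choose a holomorphic generator $\sigma$ of $\lambda$ over all of $\T$, for instance the wedge product of the normalized abelian differentials. Identify the space of $\nabla^\sigma$-flat sections over $\T$ with $V_r$. The vacuum section $\Psi$ becomes a nonzero holomorphic map $\psi:\T\to V_r$. Define
$$\xi(X)=|\sigma(X)|^{c/2}\,\psi(X).$$
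The function $\log\|\psi\|_P$ is plurisubharmonic. Hence (2) follows from \eqref{eq:curv} and Theorem \ref{thm:W}(2).

\smallskip
\noindent{\it Claim.} We have $\|\xi(fX)\|_{fP}=\|\xi(X)\|_P$ for all $f\in\Mod$.

\smallskip
\noindent{\it Proof of Claim.} Write $f_*\sigma=u_f\sigma$. By Theorem \ref{thm:CFT}(1), the map $e\mapsto u_f^{-c/2}f_*e$ is an automorphism of the space of flat sections. Since $c$ is real, it is well defined and multiplicative in $f$ up to scalars of modulus one. It is the monodromy, so it equals $\zeta(f)\rho_r(f)$ for a scalar $\zeta(f)$. Then $\log|\zeta|$ is a homomorphism from $\Mod$ to $\mathbb R$, and it vanishes because $\Mod$ has finite abelianization.

The section $\Psi$ is invariant. Therefore $\psi(fX)=u_f(fX)^{c/2}\rho_r(f)\psi(X)$, up to a scalar of modulus one. Also $|\sigma(X)|=|u_f(fX)|\,|\sigma(fX)|$. Thus $\xi(fX)=\rho_r(f)\xi(X)$ up to a scalar of modulus one, which proves the claim.

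\smallskip
It remains to bound $\|\xi(X)\|_P$ for $P$ short on $X$, since we may then rescale $\xi$. By the claim and the compactness of $\Mbar$, it is enough to work over a chart $U$ as above, on one lift to $\T$ of the sector $0\leqslant\arg z_i\leqslant2\pi$. On this lift, a fixed pants decomposition $P_U$ containing the pinched curves has bounded length. It is therefore at bounded pants distance from the short decompositions \cite{Br}, and it suffices to bound $\|\xi\|_{P_U}$.

Let $\psi_U$ be the expression of $\Psi$ in the corresponding $\nabla^{\sigma_U}$-flat frame. By Theorem \ref{thm:CFT}(1), $\|\xi\|_{P_U}$ is a constant multiple of $|\sigma_U|^{c/2}\|\psi_U\|_{P_U}$. The local monodromies are Dehn twists along curves of $P_U$. They are diagonal in the basis $e_\kk$, with eigenvalues of modulus one. So each coordinate of $\psi_U$ has the form
$$z_1^{b_1}\cdots z_n^{b_n}F,\qquad-\eta\leqslant b_i<1-\eta,$$
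with $F$ single-valued and holomorphic away from the boundary. By Theorem \ref{thm:CFT}(2), we have $F=o(|z_i|^{-1})$ near a general point of $\{z_i=0\}$. Hence $F$ extends across these points, and then to all of $U$ by Hartogs' theorem. After shrinking $U$ we obtain
$$\|\psi_U\|_{P_U}\leqslant C\,|z_1\cdots z_n|^{-\eta}.$$
Together with \eqref{eq:decay}, this proves (1).
\end{proof}

\section{Growth along Teichm\"uller geodesics}\label{sec:growth}

\subsection{Volumes}

\begin{lemma}\label{lem:v}
There is a constant $v=v(g)>0$ such that, for all $t$,
$$\int_\Q W(q_0,q_t)\,d\mu(q)=v\log\cosh t.$$
\end{lemma}

\begin{proof}
The Teichm\"uller disk of $q$ is a holomorphic copy of the hyperbolic plane of curvature $-4$. By Theorem \ref{thm:W}(2), the Laplacian of $W(q_0,\cdot)$ on this disk is a fixed multiple of the squared Weil--Petersson norm of its unit tangent vectors. This is a positive bounded function on $\Q$, independent of the point $q_0$.

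Since $\mu$ is $\mathrm{SL}_2(\mathbb R)$-invariant, the integral in the statement is a radial function on the hyperbolic plane whose Laplacian is a positive constant. It vanishes at the origin, so it is a positive multiple of $\log\cosh t$.
\end{proof}

\begin{lemma}\label{lem:glue}
There is a constant $C$ with the following property. Let $f\in\Mod$ and let $X_0,X_1,\dots,X_n=fX_0$ be points of $\T$, with $n\geqslant1$. Then $\vol(M_f)$ and $\vol(Y_f)$ are at most
$$\sum_{j=1}^n\big(W(X_{j-1},X_j)+C\big).$$
If $N_f$ is hyperbolic, the same holds for $\frac12\vol(N_f)$.
\end{lemma}

\begin{proof}
We use the following consequence of Perelman's work. If a closed oriented $3$-manifold $M$ has a Riemannian metric, and $R_-$ is the negative part of its scalar curvature, then
\begin{equation}\label{eq:yamabe}
\vol(M)\leqslant\int_M(R_-/6)^{3/2}.
\end{equation}
Indeed, by H\"older's inequality the Yamabe constant of the metric is at least $-\|R_-\|_{3/2}$. When $\vol(M)>0$, the supremum of the Yamabe constants is $-6\,\vol(M)^{2/3}$ \cite[\S93]{KL}.

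Moduli space has finite Weil--Petersson diameter. By Theorem \ref{thm:W}(1) we may therefore assume, at the cost of enlarging $C$, that every $X_j$ is in the orbit of $X_0$. Truncate both ends of each $QF(X_{j-1},X_j)$ at the level $s_0+1$. By Theorem \ref{thm:W}(3), the collars between the levels $s_0$ and $s_0+1$ are copies of $X_0\times[s_0,s_0+1]$, with metrics in a fixed $C^\infty$-compact family.

Identify the collars of consecutive pieces, reversing the interval, and interpolate between the two metrics with a fixed cutoff function. To obtain $M_f$, join the last collar to the first in the same way. To obtain $Y_f$, join these two collars to copies of $H$ with a fixed metric. The resulting metric is hyperbolic outside at most $n+1$ regions of uniformly bounded volume and curvature. Now \eqref{eq:yamabe} and Theorem \ref{thm:W}(3) give the first assertion.

Let $\tau$ be the product of the Dehn twists along $P_0$, and put $F_k=\tau^kf\tau^kf^{-1}$. The manifolds $M_{F_k}$ are Dehn fillings of $N_f$ along slopes that tend to infinity, so $\vol(M_{F_k})\to\vol(N_f)$. Apply the first assertion to the chain
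$$X_0,\ \tau^kX_0,\dots,\tau^kX_n,\ F_kX_n,\dots,F_kX_0.$$
Each term $W(X_{j-1},X_j)$ occurs twice, and the two other terms equal $W(X_0,\tau^kX_0)$. The latter is bounded independently of $k$, because $\tau$ fixes a point in the Weil--Petersson completion of $\T$. Letting $k\to\infty$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:vol}
Let $\epsilon>0$. For generic $f$, the manifold $N_f$ is hyperbolic, and each of $\vol(M_f)$, $\vol(Y_f)$ and $\frac12\vol(N_f)$ is at most $(v+\epsilon)|f|$.
\end{proposition}

\begin{proof}
Suppose that $q_0\in D$ and $q_t\in fD$. If $P_0$ and $fP_0$ share a curve, then some curve of $P_0$ has bounded extremal length on $q_t$. For almost every $q$, the extremal length of each fixed curve on $q_t$ tends to infinity. By Lemma \ref{lem:count}, the manifold $N_f$ is hyperbolic for generic $f$.

Choose $T$ with $C/T<\epsilon/2$, where $C$ comes from Lemma \ref{lem:glue}. Apply that lemma to the chain $X_0,q_0,q_T,\dots,q_{nT},fX_0$, where $n=\lfloor t/T\rfloor$. The map $g_T$ is ergodic. By Birkhoff's theorem and Lemma \ref{lem:v}, for almost every $q$ the resulting bound is
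$$\frac tT\,(v\log\cosh T+C)+o(t)\ \leqslant\ (v+\epsilon/2)\,t+o(t).$$
The proposition follows from Lemma \ref{lem:count} and \eqref{eq:compare}.
\end{proof}

\subsection{Norms}
The function $a_r(q_0,q_t)$ is a subadditive cocycle over the Teichm\"uller flow, bounded by $Cr(1+t)$. By Kingman's theorem there is a constant $\Lambda_r$ such that, for almost every $q$,
\begin{equation}\label{eq:kingman}
\lim_{t\to\infty}\frac{a_r(q_0,q_t)}t=\Lambda_r=\inf_{t>0}\frac1t\int_\Q a_r(q_0,q_t)\,d\mu.
\end{equation}

\begin{theorem}\label{thm:drift}
For every odd $r\geqslant7$ we have
$$\Lambda_r\geqslant\frac{(r-3)(r-5)}{4\pi r}\,v.$$
\end{theorem}

\begin{proof}
Take $\alpha$ and $\xi$ as in Theorem \ref{thm:psh}. For almost every $q$ we have $\xi(q_0)\neq0$. Let $P$ be short on $q_0$. Theorem \ref{thm:psh}(1) gives
$$\log\|\xi(X)\|_P\leqslant a_r(q_0,X)\qquad\text{for all }X\in\T.$$
The points $X_\theta=(e^{i\theta}q)_t$ form the circle of radius $t$ about $q_0$ in the Teichm\"uller disk. By Theorem \ref{thm:psh}(2) and the sub-mean value inequality,
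$$\log\|\xi(q_0)\|_P\leqslant\frac1{2\pi}\int_0^{2\pi}\Big(a_r(q_0,X_\theta)-\frac{2\alpha}\pi W(q_0,X_\theta)\Big)d\theta.$$
Call the right side $I_t(q)$. Then $\liminf I_t(q)/t\geqslant0$ almost everywhere, and $|I_t|/t$ is uniformly bounded for $t\geqslant1$. By Fatou's lemma, the rotation invariance of $\mu$, and Lemma \ref{lem:v},
$$0\leqslant\lim_{t\to\infty}\frac1t\int_\Q I_t\,d\mu=\Lambda_r-\frac{2\alpha}\pi\,v.$$
Now let $\alpha$ increase to $(r-3)(r-5)/8r$.
\end{proof}

In particular,
\begin{equation}\label{eq:strict}
\Lambda_r>\frac{r-8}{4\pi}\,v.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Put $a_\infty=\limsup_r\frac{4\pi}ra_r$. This function satisfies the triangle inequality, and Lemma \ref{lem:norms}(2) bounds $\frac{4\pi}ra_r(q_0,q_t)$ by a constant times $1+t$, uniformly in $r$. For every $t>0$, Fatou's lemma, \eqref{eq:kingman} and Theorem \ref{thm:drift} give
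$$\frac1t\int_\Q a_\infty(q_0,q_t)\,d\mu\geqslant\limsup_r\frac{4\pi}r\Lambda_r\geqslant v.$$
By Kingman's theorem, $\lim a_\infty(q_0,q_t)/t\geqslant v$ almost everywhere. Let $\epsilon'>0$. Lemma \ref{lem:norms}(1), Lemma \ref{lem:count} and \eqref{eq:compare} show that a generic $f$ satisfies
$$\limsup_r\frac{2\pi}r\log TV_r(N_f)=2\limsup_r\frac{4\pi}r\log\|\rho_r(f)\|\geqslant2(v-\epsilon')|f|.$$
By Proposition \ref{prop:vol}, generically $N_f$ is hyperbolic and $\vol(N_f)\leqslant2(v+\epsilon')|f|$. Since $v>0$, it suffices to take $\epsilon'$ small.
\end{proof}

\section{Eigenvalues and closed manifolds}\label{sec:closed}

In this section $r$ is fixed, and we write $\rho=\rho_r$ and $\Lambda=\Lambda_r$.

\subsection{The spectral radius}

\begin{proof}[Proof of Theorem \ref{thm:spectral}]
Let $\|\cdot\|_X$ be the maximum of the norms $\|\cdot\|_P$ with $P$ short on $X$. By Lemma \ref{lem:norms}(2), Oseledets' theorem applies to the norms $\|\cdot\|_{q_t}$, and the top exponent is $\Lambda$. For almost every $q\in\widetilde\Q$ we get an equivariant, flow-invariant splitting $V_r=E(q)\oplus F(q)$. Here $E(q)$ is the space with exponent $\Lambda$, and $F(q)$ is the sum of the other spaces.

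The space $F(q)$ is determined by growth rates as $t\to+\infty$, and $E(q)$ by growth rates as $t\to-\infty$. Rays defined by the same uniquely ergodic foliation stay at bounded distance \cite{Mas1}. So $F(q)$ depends only on one of the two projective foliations of $q$, and $E(q)$ only on the other. By the product structure of $\mu$,
\begin{equation}\label{eq:transverse}
E(q')\cap F(q)=0\qquad\text{for almost every pair }(q,q').
\end{equation}

Suppose that $q_0\in D$ and $q_t\in fD$. Put $q'=f^{-1}g_tq$ and $L=\rho(f)^{-1}$, so that $LE(q)=E(q')$. Fix $\epsilon>0$ smaller than half the gap between $\Lambda$ and the next exponent. Outside a set of $q$ whose measure tends to zero as $t\to\infty$, we have
$$\|Lx\|\geqslant e^{(\Lambda-\epsilon)t}\|x\|\ \text{ on }E(q),\qquad\|Lx\|\leqslant e^{(\Lambda-2\epsilon)t}\|x\|\ \text{ on }F(q).$$
By mixing, $F(q)$ and $E(q')$ become independent as $t\to\infty$. In view of \eqref{eq:transverse}, after removing a further set of arbitrarily small measure we may assume, for large $t$, that the unit vectors of $E(q')$ are at distance at least $\beta$ from $F(q)$, where $\beta>0$ does not depend on $t$.

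Let $\mathcal C$ be the cone of vectors $x$ at distance at least $\frac\beta2\|x\|$ from $F(q)$. Write $x\in\mathcal C$ as $e+y$ with $e\in E(q)$ and $y\in F(q)$. Then $\|e\|\geqslant\frac\beta2\|x\|$ and $\|y\|\leqslant(1+\frac2\beta)\|e\|$. Hence $\|Ly\|\leqslant(1+\frac2\beta)e^{-\epsilon t}\|Le\|$. For large $t$ it follows that
$$Lx\in\mathcal C\qquad\text{and}\qquad\|Lx\|\geqslant\tfrac\beta4e^{(\Lambda-\epsilon)t}\|x\|.$$
Iterating, we see that the spectral radius of $L$ is at least $\frac\beta4e^{(\Lambda-\epsilon)t}$. It equals that of $\rho(f)$, which is the adjoint of $L$ for $\langle\,,\rangle$.

By Lemma \ref{lem:count}, the spectral radius of $\rho(f)$ is at least $e^{(\Lambda-2\epsilon)|f|}$ for generic $f$. For small $\epsilon$, the theorem follows from \eqref{eq:strict} and Proposition \ref{prop:vol}.
\end{proof}

\subsection{Avoiding hyperplanes}
To treat closed manifolds, we must show that a fixed linear function of $\rho(f)$ is rarely much smaller than $\|\rho(f)\|$.

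\begin{lemma}\label{lem:escape}
Let $r\geqslant5$ be prime and let $\epsilon>0$. For every sufficiently large $T$ there is $\theta>0$ such that every linear form $\ell$ on $\End(V_r)$ satisfies
$$\big|\{h\in B(T):\ |\ell(\rho(h))|<\theta\|\ell\|\}\big|\leqslant\epsilon e^{mT}.$$
\end{lemma}

\begin{proof}
In a basis of colored graphs, the projective representation $\rho$ is defined over $\mathbb Q(A)$. It has a unitary Galois conjugate $\rho'$. By the theorem of Larsen and Wang \cite{LW}, the image of $\rho'$ is dense in $G=\mathrm{PU}(\dim V_r)$.

\smallskip
\noindent{\it Claim.} There is $C$ such that every closed set $Z\subset G$ satisfies
$$\limsup_{t\to\infty}p_t\big(\rho'^{-1}(Z)\big)\leqslant C\,\mathrm{Haar}(Z).$$

\smallskip
\noindent{\it Proof of Claim.} The group $\mathrm{SL}_2(\mathbb R)$ acts on $(\widetilde\Q\times G)/\Mod$ through the first factor, preserving a finite measure. The flow $g_t$ is ergodic, by Hopf's argument as in \cite{Mas2}. Indeed, the forward Birkhoff average of a compactly supported continuous function at $(q,k)$ depends only on $k$ and on one projective foliation of $q$. The backward average depends only on $k$ and on the other foliation. The two averages agree almost everywhere, so they depend only on $k$. They are invariant under a dense subgroup of $G$, hence constant. By the Howe--Moore theorem, the flow is mixing.

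Let $O\subset G$ be a neighborhood of the identity, and let $\widetilde D=\{q:q_0\in D\}$. Suppose that $(q,k)\in\widetilde D\times O$ and $q_t\in fD$ with $\rho'(f)\in Z$. Then $(g_tq,k)$ is equivalent to a point of $\widetilde D\times Z^{-1}O$. By mixing, the upper limit in the claim is at most $C\,\mathrm{Haar}(Z^{-1}O)$. Shrinking $O$ proves the claim.

\smallskip
For $\ell\neq0$ put $E_\ell=\{h:\ell(\rho(h))=0\}$. The matrices $\rho(E_\ell)$ span a proper subspace defined over $\mathbb Q(A)$. Hence $\rho'(E_\ell)$ lies in a hyperplane section of $G$. Such a section has measure zero, since the unitary group is connected and spans the matrix algebra.

The space of hyperplanes is compact. So there are finitely many closed subsets of $G$, each of arbitrarily small measure, such that every hyperplane section lies in one of them. The claim gives $\sup_{\ell\neq0}p_t(E_\ell)\to0$. By Lemma \ref{lem:count}, for large $T$ we have
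$$|E_\ell\cap B(T)|\leqslant\epsilon e^{mT}\qquad\text{for all }\ell\neq0.$$
If no $\theta$ worked for such a $T$, then a limit of forms of norm one would vanish on more than $\epsilon e^{mT}$ elements of the finite set $B(T)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:coeff}
Let $r\geqslant5$ be prime, let $\ell$ be a nonzero linear form on $\End(V_r)$, and let $\epsilon>0$. For generic $f$,
$$|\ell(\rho(f))|\geqslant e^{-\epsilon|f|}\,\|\rho(f)\|.$$
\end{proposition}

\begin{proof}
Fix $\beta>0$. We will find $\theta_0>0$ such that $|\ell(\rho(f))|\geqslant\theta_0\|\rho(f)\|$ for all but $4\beta e^{mR}$ elements of $B(R)$, when $R$ is large. As $\beta$ is arbitrary, this suffices.

\smallskip
\noindent{\it Claim.} There is $J$ such that, for every $T$ and all large $R$, all but $\beta e^{mR}$ elements of $B(R)$ can be written as
$$f=hf',\qquad h\in B(T+J),\quad f'\in B(R-T+J).$$

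\smallskip
\noindent{\it Proof of Claim.} Suppose that $q_0\in D$ and $q_t\in fD$, with $t\geqslant T$. If $q_T$ is within distance $J-3$ of an orbit point $hX_0$, then $|h|\leqslant T+J$ and $|h^{-1}f|\leqslant|f|-T+J$. Since $\mu$ is finite and flow-invariant, the measure of the $q$ with no such orbit point tends to zero as $J\to\infty$, uniformly in $T$. The claim follows from Lemma \ref{lem:count}.

\smallskip
Define a seminorm on $\End(V_r)$ by $\ell^*(L)=\sup_{\|Z\|\leqslant1}|\ell(ZL)|$. For each $f'$, apply Lemma \ref{lem:escape} on $B(T+J)$, with a parameter $\epsilon'$, to the form $Z\mapsto\ell(Z\rho(f'))$. The number of pairs $(h,f')$ as in the claim with
$$|\ell(\rho(hf'))|<\theta\,\ell^*(\rho(f'))$$
is at most
$$\epsilon'e^{m(T+J)}\,|B(R-T+J)|\leqslant C\epsilon'e^{2mJ}e^{mR}.$$
Choose $\epsilon'$ with $C\epsilon'e^{2mJ}\leqslant\beta$, and then choose $T$ and $\theta$ by the lemma. We have $\ell^*(\rho(hf'))\leqslant\|\rho(h)\|\,\ell^*(\rho(f'))$, and $h$ ranges over a finite set. So there is $\theta_1>0$ such that
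\begin{equation}\label{eq:left}
|\ell(\rho(f))|\geqslant\theta_1\,\ell^*(\rho(f))
\end{equation}
for all but $2\beta e^{mR}$ elements of $B(R)$.

Since $|f^{-1}|=|f|$, the claim also holds for factorizations $f=f'h$. The algebra $\End(V_r)$ is simple, so
$$L\longmapsto\sup_{\|Z\|,\|Z'\|\leqslant1}|\ell(ZLZ')|$$
is a norm. Hence there is $b>0$ with the following property: for each $f'$ there is $Z$ with $\|Z\|\leqslant1$ such that the form $Z'\mapsto\ell(Z\rho(f')Z')$ has norm at least $b\|\rho(f')\|$. Apply Lemma \ref{lem:escape} to this form and count pairs as before. We get $\theta_2>0$ such that
\begin{equation}\label{eq:right}
\ell^*(\rho(f))\geqslant\theta_2\,\|\rho(f)\|
\end{equation}
for all but $2\beta e^{mR}$ elements of $B(R)$. By \eqref{eq:left} and \eqref{eq:right}, we may take $\theta_0=\theta_1\theta_2$.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
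Let $M$ be $M_f$ or $Y_f$. By \eqref{eq:TV}, in each case $TV_r(M)=|\ell(\rho(f))|^2$ for a nonzero linear form $\ell$ that does not depend on $f$.

Let $\epsilon>0$. By \eqref{eq:kingman}, \eqref{eq:compare} and Lemma \ref{lem:count}, a generic $f$ satisfies $\log\|\rho(f)\|\geqslant(\Lambda-\epsilon)|f|$. Propositions \ref{prop:coeff} and \ref{prop:vol} then give, for generic $f$,
$$\frac{2\pi}r\log TV_r(M)\geqslant\frac{4\pi}r(\Lambda-2\epsilon)|f|,\qquad\vol(M)\leqslant(v+\epsilon)|f|.$$
By \eqref{eq:strict} we have $\frac{4\pi}r(\Lambda-2\epsilon)\geqslant(1-\frac8r)(v+\epsilon)$ when $\epsilon$ is small. The theorem follows.
\end{proof}

\end{document}
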